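\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\g{\mathbf{g}}
\def\m{\mathbf{m}}
\def\bb{\mathbf{b}}
\def\R{\mathbb{R}}
\def\al{\alpha}
\def\be{\beta}
\def\eps{\epsilon}
\def\LL{\mathcal{L}}
\def\UU{\mathcal{U}}
\def\VV{\mathcal{V}}
\def\XX{\mathcal{X}}
\def\YY{\mathcal{Y}}
\def\ZZ{\mathcal{Z}}
\def\MM{\mathcal{M}}
\def\DD{\mathcal{D}}
\def\KK{\mathcal{K}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}
\title[Generic black holes with a massive field]{The Einstein-Klein-Gordon coupled system: generic black holes do not settle down to rotating Kerr solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
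\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Einstein-Klein-Gordon system and its final states}

A Lorentzian metric $\g$ on a four dimensional manifold and a field $\phi$ with values in $\R^n$ solve the Einstein-Klein-Gordon system if
\begin{equation}\label{EKG}
\mathbf{R}_{\al\be}=\partial_\al\phi\cdot\partial_\be\phi+\VV(\phi)\g_{\al\be},\qquad \square_\g\phi=\nabla\VV(\phi).
\end{equation}
Throughout, the potential is smooth and $\VV(\phi)=\mu^2|\phi|^2/2+O(|\phi|^3)$ with $\mu>0$. The case $n=1$, $\VV=\phi^2/2$ is the one studied by Ionescu--Pausader \cite{IoPa}, who showed that small localized perturbations of Minkowski space disperse. For large data the guiding picture is the final state conjecture \cite{Pe}: a generic asymptotically flat solution should resolve into radiation and finitely many Kerr black holes moving away from each other.

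We show that, for generic solutions of \eqref{EKG}, none of these black holes can rotate. There are two main results, both valid for every $\mu>0$:

(1) The data whose development settles down to any finite number of subextremal Kerr black holes, at least one of them rotating, form a meagre set. No symmetry, smallness or rate of convergence is assumed.

(2) Every solution that stays close to such a configuration has compactly supported perturbations of size $\eps$ for which the scalar field reaches a fixed size in time $\approx\log(1/\eps)$.

\subsubsection{Initial data}
An initial data set on a $3$-manifold $S$ is a smooth solution $d=(\overline{g},k,\phi_0,\phi_1)$ of the constraint equations
\begin{equation}\label{constr}
\overline{R}+(\operatorname{tr}k)^2-|k|^2=|\phi_1|^2+|\overline{D}\phi_0|^2+2\VV(\phi_0),\qquad \overline{D}_j\operatorname{tr}k-\overline{D}^ik_{ij}=\phi_1\cdot\overline{D}_j\phi_0.
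\end{equation}
Its maximal globally hyperbolic development \cite{CBG,Ri} is denoted by $\MM(d)$. We call a topological space $\DD$ of initial data sets on $S$ \emph{admissible} if it has the following two properties.

(a) The topology of $\DD$ is at least as fine as the $C^\infty_{loc}$ topology.

(b) If $d\in\DD$ and $d_\eps$ are initial data sets that equal $d$ outside a fixed compact set and converge to $d$ in $C^\infty$, then $d_\eps\in\DD$ for small $\eps$ and $d_\eps\to d$ in $\DD$.

The usual spaces of smooth asymptotically flat data, defined by weighted norms with any rates of decay, are admissible. They are also completely metrizable, so complements of meagre sets in them are dense.

\subsubsection{Final regions}
For $|a|<M$ let $r_\pm:=M\pm\sqrt{M^2-a^2}$, $\Delta:=r^2-2Mr+a^2$, and $\varrho^2:=r^2+a^2\cos^2\theta$. Let $\m$ be the Minkowski metric. In the ingoing coordinates $(u,r,\theta,\varphi)$ and the Kerr--Schild coordinates
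\[
t'=u-r,\qquad x_1'+ix_2'=(r+ia)e^{i\varphi}\sin\theta,\qquad x_3'=r\cos\theta,
\]
the Kerr metric is $\m+2Mr\varrho^{-2}(du-a\sin^2\theta\,d\varphi)^2$. We describe a moving black hole by a parameter $b=(M,a,\Lambda,r_0)$, where $\Lambda$ is a proper orthochronous Lorentz transformation and $r_0\in(M,r_+)$. In the coordinates $(t,x)=\Lambda(t',x')$ the Kerr metric and the function $r$ take the form
\[
\g_b=\m+\gamma_b(x-v_bt),\qquad r=r_b(x-v_bt),\qquad |v_b|<1 .
\]
The function $t$ is a time function for $\g_b$, since the light cones of $\g_b$ lie inside those of $\m$.

\begin{definition}\label{final}
Let $\bb=(b_1,\ldots,b_N)$, $N\geq1$, and $\delta>0$. Given smooth curves $z_j:[0,\infty)\to\R^3$ let
\[
r^{(j)}(t,x):=r_{b_j}(x-z_j(t)),\qquad \UU:=\{(t,x):\,t\geq0,\ r^{(j)}\geq r_{0,j}\text{ for all }j\},
\]
and let $\UU_t$ be the time slices of $\UU$. A smooth solution $(\g,\phi)$ of \eqref{EKG} in $\UU$ is \emph{$(\bb,\delta)$-close} if $|z_i-z_j|\geq1/\delta$ for $i\neq j$, $\|\dot z_j-v_{b_j}\|_{C^{10}}\leq\delta$ for all $j$, and
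\begin{equation}\label{close}
\Big\|\g-\m-\sum_{j=1}^N\gamma_{b_j}(x-z_j(t))\Big\|_{C^{10}(\UU)}+\|\phi\|_{C^{10}(\UU)}\leq\delta.
\end{equation}
A \emph{$(\bb,\delta)$-final region} of $\MM(d)$ is a time oriented embedding of such a solution onto a closed subset of $\MM(d)$, with $\UU_0$ contained in a smooth spacelike Cauchy hypersurface. The development \emph{settles down to} $\bb$ if it has a $(\bb,\delta)$-final region for every $\delta>0$. We say that $\bb$ is \emph{rotating} if $a_j\neq0$ for some $j$.
\end{definition}

The norms in \eqref{close} are unweighted. In particular, radiation that escapes to infinity and decays uniformly is allowed.

\subsection{The main theorems}

\begin{theorem}\label{Main}
Let $\DD$ be an admissible space of initial data sets.

(i) For every rotating $\bb$ there is $\delta_1(\bb)>0$ such that the set of $d\in\DD$ for which $\MM(d)$ has a $(\bb,\delta_1(\bb))$-final region is meagre.

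(ii) The set of $d\in\DD$ for which $\MM(d)$ settles down to some rotating $\bb$, with any number of black holes, is meagre.
\end{theorem}

Thus, if a generic solution settles down to subextremal Kerr black holes, then all of them are Schwarzschild black holes. By part (i), a generic solution cannot even remain near a rotating configuration. We do not prove that generic solutions settle down at all, and we do not treat extremal black holes.

Theorem \ref{Main} rests on the following quantitative statement. Let $r'_{0,j}:=(r_{0,j}+r_{+,j})/2$ and let $\UU'\subseteq\UU$ be the region where $r^{(j)}\geq r'_{0,j}$ for all $j$.

\begin{theorem}\label{Inst}
Assume that $\bb$ is rotating and $\delta_2>0$. There are constants $0<\delta_1<\delta_0<\delta_2$ and $C\geq1$ with the following property. Let $(\g,\phi)$ be any $(\bb,\delta_1)$-close solution, with data $d$ on $\UU_0$. Then there are initial data sets $d_\eps$ on $\UU_0$, $0<\eps\ll1$, such that:

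(i) $d_\eps=d$ outside a fixed compact subset of the interior of $\UU_0$, and $d_\eps-d=O(\eps)$ in every $C^k$ norm;

(ii) the solution $(\g_\eps,\phi_\eps)$ with data $d_\eps$, in wave map gauge relative to $\g$, is smooth in $\UU'\cap\{t\leq T_\eps\}$ and satisfies $\|\g_\eps-\g\|_{C^2}\leq\delta_2$ there, where $C^{-1}\log(1/\eps)\leq T_\eps\leq C\log(1/\eps)$;

(iii) $|\phi_\eps|>\delta_0$ at a point where $T_\eps-1\leq t\leq T_\eps$ and $3M_j\leq r^{(j)}\leq4M_j$ for some $j$.
\end{theorem}

\subsubsection{Stability results}
The nonlinear stability of Minkowski space is due to Christodoulou--Klainerman \cite{ChKl} in vacuum, and to LeFloch--Ma \cite{LeMa}, Wang \cite{Wa} and Ionescu--Pausader \cite{IoPa} in the presence of a massive field. In vacuum the Kerr family is stable as well. This was proved by Klainerman--Szeftel and Giorgi--Klainerman--Szeftel \cite{KlSz,GKS} for slow rotation, and recently by Hintz \cite{Hi} and Szeftel \cite{Sz} in the full subextremal range. So an open set of data leads to a rotating Kerr black hole when there is no scalar field, while by Theorem \ref{Main} only a meagre set does when a massive field is present.

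\subsubsection{Superradiance}
The linear mechanism behind our results was found by Damour--Deruelle--Ruffini \cite{DDR}, Zouros--Eardley \cite{ZoEa} and Detweiler \cite{De}. The resulting loss of spin is expected in the physics literature \cite{ArDu}. The closest rigorous results are those of Shlapentokh-Rothman \cite{Sh}, who constructed growing Klein-Gordon modes on each rotating subextremal Kerr background for an open family of masses, and of Chodosh--Shlapentokh-Rothman \cite{ChSh}, who constructed hairy black holes bifurcating from Kerr. It is pointed out in \cite[Chapter 1]{IoPa} that these works leave room for a stability theorem for Kerr only in some stronger topology. Theorem \ref{Main} rules this out in every admissible topology.

We need several growing modes for the given mass $\mu$ (compare \cite[Open problem 7]{DaRo}). This is not contained in \cite{Sh}, so we include a proof.

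\subsection{Main ideas}

Instability of the Kerr solution itself would not imply Theorem \ref{Main}. The exterior dynamics is not reversible, so an unstable equilibrium could still attract an open set of data. We have to destabilize \emph{every} solution that approaches a rotating configuration, without knowing its gauge, its history or its rate of convergence.

\subsubsection{An invariant cone}
We use the unknown solution as the background for the gauge. We then show that the difference of two solutions preserves a cone, in which the growing scalar modes dominate everything else. The metric does not compete with these modes because linearized gravity on Kerr has no growing modes. This is the theorem of Andersson--H\"afner--Whiting \cite{AHW}, based on \cite{Wh}, and it is the only deep result we use.

\subsubsection{High frequencies}
The background differs from Kerr in the principal part of the equations, by an amount which need not decay. A perturbative argument would therefore lose a derivative at each time step. We recover it with a two-norm estimate, which says that the highest derivatives grow only polynomially, up to lower order terms. The use of two norms is borrowed from the theory of transfer operators \cite{KeLi}. Reading off the essential spectrum from transport along rays is familiar in fluid dynamics \cite{Vi,FSV}. The geometric inputs are the red-shift effect \cite{DaRo} and the polynomial growth of parallel transport along null geodesics (compare \cite{Ma,Hi0}).

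\subsubsection{The constraint equations}
The perturbations must have compact support, so that they can be transported back to the initial hypersurface. As in gluing theory \cite{CoSc,ChDe}, there are two obstructions, energy and angular momentum. We remove their linear part using the abundance of growing modes, and their quadratic part using wave packets placed inside the black hole. The use of oscillations to adjust these charges, and of Bogovskii-type operators, is in the spirit of \cite{CzRo,MOT}.

\subsubsection{Organization}
In section \ref{setup} we set up the equations and state the main bootstrap proposition. In section \ref{secmodes} we construct the growing modes, and in section \ref{seclin} we analyze the linear flow of one black hole. The bootstrap proposition is proved in section \ref{secboot}, and the constraint equations are solved in section \ref{secconstr}. The two theorems are proved in section \ref{secmain}.

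\section{The main construction and preliminary estimates}\label{setup}

We fix $\bb$ with $a_1\neq0$. Unless stated otherwise, constants $c,C>0$ depend only on $\bb$ and $\VV$, and further dependence is shown by subscripts.

\subsection{The reduced equations}\label{reduced}
Let $(\g,\phi)$ be a $(\bb,\delta)$-close solution, with $\delta$ small. We look for a second solution $(\g+h,\phi+\psi)$ in the wave map gauge
\begin{equation}\label{gauge}
(\g+h)^{\al\be}\big(\Gamma[\g+h]^\nu_{\al\be}-\Gamma[\g]^\nu_{\al\be}\big)=0 .
\end{equation}
Since $(\g,\phi)$ is a solution, the reduced equations for $w:=(h,\psi)$ have the form
\begin{equation}\label{red}
\LL w:=(\g+h)^{\al\be}\partial_\al\partial_\be w+\mathcal{B}^\al\partial_\al w+\mathcal{C}w=0 .
\end{equation}
The matrices $\mathcal{B}^\al,\mathcal{C}$ are smooth functions of the $2$-jet of $(\g,\phi)$ and the $1$-jet of $w$. If we evaluate the coefficients at $(\g,\phi)=(\g_b,0)$ and $w=0$ we get the operator
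\[
\LL_b(h,\psi):=\big(\square_{\g_b}h_{\al\be}+2\mathbf{R}[\g_b]_{\al\mu\be\nu}h^{\mu\nu},\ \square_{\g_b}\psi-\mu^2\psi\big).
\]
For $(\g,\phi)=(\m,0)$ we get its flat version $\LL_\infty$. We write $W:=(w,\partial_tw)$ and $\|W\|_s:=\|w\|_{H^s}+\|\partial_tw\|_{H^{s-1}}$, with norms taken on a time slice.

Given an initial data set close to that of $(\g,\phi)$, we define $W(0)$ by keeping the lapse and the shift unchanged, and determining their time derivatives from \eqref{gauge}. The solution of \eqref{red} then gives a solution of \eqref{EKG} in the domain of dependence of the data, see \cite{Ri}. We solve \eqref{red} in $\UU'$. The boundaries $\{r^{(j)}=r'_{0,j}\}$ are spacelike, and future causal curves can only leave $\UU'$ through them, so no boundary conditions are needed.

\subsection{The linear flow of one black hole}
In the coordinates $(t,y)$, $y=x-v_bt$, the operator $\LL_b$ is stationary. It defines a strongly continuous semigroup $S_b(t)$ on
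\[
X^s_b:=H^s(\Sigma_b)\times H^{s-1}(\Sigma_b),\qquad \Sigma_b:=\{y:\,r_b(y)\geq r'_0\}.
\]
We write $S_j$, $X_j^s$ when $b=b_j$. The following proposition is proved in section \ref{seclin}.

\begin{proposition}\label{dich}
There are $0<\eta_-<\eta_+$ and bounded finite rank projections $\Pi_j$ on $X^4_j$, commuting with $S_j(t)$ and with ranges $E_j$, such that:

(i) for $t\geq0$, $\|S_j(t)W\|_4\geq ce^{\eta_+t}\|W\|_4$ if $W\in E_j$, and $\|S_j(t)W\|_4\leq Ce^{\eta_-t}\|W\|_4$ if $\Pi_jW=0$;

(ii) the elements of $E_j$ have no metric component, and $\dim E_1\geq3$;

(iii) if $W\in E_j$ and $(0,\psi)$ is the corresponding solution, then
\[
\sup\{|\psi(t,y)|:\,0\leq t\leq1,\ 3M_j\leq r_{b_j}(y)\leq4M_j\}\geq c\|W\|_4 .
\]
\end{proposition}

\subsection{The main bootstrap proposition}
Fix a smooth function $\chi:\R^3\to[0,1]$, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$. For a large parameter $R$ let $\chi_j:=\chi((x-z_j(t))/R)$ and $\chi_0:=1-\sum_{j\geq1}\chi_j$. If $W$ is defined on $\UU'_t$ we regard $\chi_jW$ as an element of $X_j^4$, using the coordinate $y=x-z_j(t)$, and we define
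\[
\XX(W):=\sum_{j=1}^N\|\Pi_j\chi_jW\|_4,\quad \YY(W):=\|\chi_0W\|_4+\sum_{j=1}^N\|(1-\Pi_j)\chi_jW\|_4,\quad \ZZ(W):=\|W\|_5 .
\]
Notice that $\|W\|_4\leq\XX(W)+\YY(W)$ and $\XX(W)\leq C\ZZ(W)$.

\begin{proposition}\label{boot}
There are $T\geq3$ and $L_0\geq1$ with the following property. Let $\al\in(0,1)$ and $L\geq L_0$, let $R$ be large depending on $\al$, and let $\delta_*$ be small depending on $\al,L,R$. Assume that $(\g,\phi)$ is $(\bb,\delta_*)$-close, and that $W(t_0)$ is smooth, has bounded support, and satisfies $\ZZ(W(t_0))\leq\delta_*$ and
\begin{equation}\label{cone}
\YY(W)\leq\al\XX(W),\qquad \ZZ(W)\leq L\XX(W).
\end{equation}
Then the solution of \eqref{red} exists for $t\in[t_0,t_0+T]$ and $\|W(t)\|_5\leq C\|W(t_0)\|_5$. Moreover $W(t_0+T)$ satisfies \eqref{cone}, and $\XX(W(t_0+T))\geq2\XX(W(t_0))$.
\end{proposition}

\subsection{Some lemmas}
We call an operator $\LL$ on $[0,T]\times\Sigma_b$ a \emph{$\delta$-perturbation} of $\LL_b$ if
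\[
\LL-\LL_b=A^{\al\be}\partial_\al\partial_\be+B^\al\partial_\al+B,
\]
where the coefficients are smooth, the $A^{\al\be}=A^{\be\al}$ are real scalars, and all space-time derivatives of the coefficients of order $\leq4$ have norm $\leq\delta$ in $L^\infty_t(L^2+L^\infty)$. Perturbations of $\LL_\infty$ on $[0,T]\times\R^3$ are defined in the same way.

\begin{lemma}\label{energy}
Let $T\geq1$, $s\in\{4,5\}$, and let $\delta$ be small depending on $T$. Assume that $\LL w=0$ for $t\in[0,T]$, where $w$ is smooth and has bounded support.

(i) If $\LL$ is a $\delta$-perturbation of $\LL_b$ then $\sum_{|\gamma|\leq s}\|\partial^\gamma_{t,y}w(t)\|_{L^2}\leq C_T\|W(0)\|_s$ and
\begin{equation}\label{diff}
\|W(t)-S_b(t)W(0)\|_4\leq C_T\delta\|W(0)\|_5 .
\end{equation}

(ii) If $\LL$ is a $\delta$-perturbation of $\LL_\infty$ then $\|W(t)\|_s\leq C(1+T)\|W(0)\|_s$.
\end{lemma}

\begin{proof}
By Sobolev embedding $\|A\|_{C^2}\lesssim\delta$. Higher time derivatives of $w$ are controlled by the equation. The Leibniz rule then gives, at each time and for $|\gamma|\leq s-1$,
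\begin{equation}\label{leib}
\|\partial^\gamma(\LL-\LL_b)w-A^{\al\be}\partial_\al\partial_\be\partial^\gamma w\|_{L^2}\lesssim\delta\|W\|_s .
\end{equation}
The first bound in (i) is therefore the standard energy estimate, in which the flux through the spacelike boundary has the good sign. The bound \eqref{diff} follows from Duhamel's formula, since $\|\LL_bw\|_{H^3}\lesssim\delta\|W\|_5$. In (ii) the energy norm, which is comparable to $\|\partial w\|_{H^{s-1}}+\|\psi\|_{L^2}$, has time derivative $O(\delta\|W\|_s)$. We combine this with $\frac{d}{dt}\|h\|_{L^2}\leq\|\partial_th\|_{L^2}$ and Gronwall's inequality.
\end{proof}

In the next lemma $|\cdot|$ is the Euclidean norm of the Cartesian components.

\begin{lemma}\label{geod}
Consider a null geodesic of $\g_b$ that stays in $\{r\geq r_0\}$ for $t\in[t_0,t_1]$. Let $P(t)$ be its affine tangent vector and $\be:=|P(t_1)|/|P(t_0)|$. Then $\be\leq C$. Parallel transport of vectors or covectors from $t_0$ to $t_1$ has norm at most $C(1+t_1-t_0)^2\be^{-1}$.
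\end{lemma}

\begin{proof}
{\bf Step 1.} We may assume that $P$ is future directed. Let $\xi:=P^\flat$. In ingoing coordinates
\[
\varrho^2\g_b^{-1}(\xi,\xi)=\Delta\xi_r^2+2\big((r^2+a^2)\xi_u+a\xi_\varphi\big)\xi_r+\mathcal{Q},\qquad \mathcal{Q}:=\xi_\theta^2+\Big(a\sin\theta\,\xi_u+\frac{\xi_\varphi}{\sin\theta}\Big)^2,
\]
and $\xi_u,\mathcal{Q}$ are conserved. For $r\geq3M$ the field $\partial_u$ is uniformly timelike, so $|P|\approx|\xi_u|\lesssim|P(t_0)|$ there. It remains to consider a segment contained in $\{r\leq3M\}$, where $|P|^2\approx\xi_r^2+\xi_u^2+\mathcal{Q}$. We have $\xi_r\geq0$ because $-\partial_r$ is future null. Hamilton's equations give, in a future directed parametrization,
\[
\dot\xi_r=-2(r-M)\xi_r^2-4r\xi_u\xi_r .
\]
Since $r\geq r_0>M$, the component $\xi_r$ decreases whenever $\xi_r>6M|\xi_u|/(r_0-M)$. Thus $\be\leq C$.

{\bf Step 2.} Let $P^0:=dt(P)\approx|P|$ and $\ell:=P/P^0$. Let $e_1,e_2$ be parallel orthonormal vectors, orthogonal to $P$ and tangent to the time slice at $t_0$. Write $e_i=e_i^\perp+\zeta_iP$ with $dt(e_i^\perp)=0$. The vectors $e_i^\perp$ are orthonormal, hence bounded. Differentiating $\zeta_i=dt(e_i)/dt(P)$ gives $\dot\zeta_i=\nabla^2t(\ell,e_i^\perp)/P^0$. By Step 1, applied on subintervals,
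\[
|\zeta_iP|(t_1)\lesssim\int_{t_0}^{t_1}\frac{P^0(t_1)}{P^0(t)}\,dt\lesssim t_1-t_0 .
\]
Let $e$ be the parallel null vector orthogonal to $e_1,e_2$ with $\g_b(e,P)=-P^0(t_0)$. Complete $\ell,e_1^\perp,e_2^\perp$ to a bounded null frame by a vector $\underline{\ell}$. At time $t_1$ the $\underline{\ell}$ component of $e$ is $O(\be^{-1})$. Orthogonality to $e_i$ shows that its $e_i^\perp$ components are $O(\be^{-1}(t_1-t_0))$. Nullity then shows that its $\ell$ component is $O(\be^{-1}(t_1-t_0)^2)$. This bounds the parallel frame $(P/P^0(t_0),e,e_1,e_2)$ as claimed. Covectors are obtained by lowering the index.
\end{proof}

\section{Growing modes}\label{secmodes}

\begin{proposition}\label{modes}
Assume $0<|a|<M$. There are infinitely many $\omega$ with $\Im\omega>0$ for which the equation $\square\psi=\mu^2\psi$ on Kerr has a nonzero solution $e^{-i\omega t'}\Psi(x')$, where $\Psi$ is smooth for $r>r_-$ and all its derivatives are $O(r^Ce^{-r\Im\omega})$ at infinity.
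\end{proposition}

\begin{proof}
{\bf Step 1.} Fix an integer $m$ with $F:=am-2Mr_+\mu>0$, and let $\ell\geq|m|$ be large. In Steps 1--3 the constants may depend on $m$ but not on $\ell$. Let $D$ be a small disc centered at $\mu$, whose radius may depend on $\ell$. For $\omega\in D$ the operator
\[
-\frac{1}{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{m^2}{\sin^2\theta}+a^2(\mu^2-\omega^2)\cos^2\theta
\]
has an analytic eigenvalue $\lambda(\omega)$, real for real $\omega$, with $\lambda(\mu)=\ell(\ell+1)$ and $|\lambda'|\leq3a^2\mu$. Let $Y(\theta)$ be its eigenfunction. In Boyer--Lindquist coordinates, $\psi=e^{-i\omega t+im\varphi}Y(\theta)\Delta^{-1/2}f(r)$ is a solution if (see \cite[Section 2]{Sh})
\begin{equation}\label{ode}
f''+Qf=0,\qquad Q:=\frac{K^2+M^2-a^2}{\Delta^2}-\frac{\mu^2r^2+a^2\omega^2-2am\omega+\lambda}{\Delta},
\end{equation}
where $K:=(r^2+a^2)\omega-am$. Let $f_H$ be the Frobenius solution with
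\[
\Delta^{-1/2}f_H=(r-r_+)^{-iK(r_+)/(r_+-r_-)}(1+O(r-r_+)).
\]
It is analytic in $\omega\in D$, and the corresponding $\psi$ extends smoothly to $r>r_-$ in ingoing coordinates. For $\omega=\mu$ the Wronskian identity gives
\begin{equation}\label{flux}
\Im(\overline{f_H}f_H')\equiv F>0 .
\end{equation}
Let $r_1:=A\ell^2$, where $A$ is a large constant. For $r\geq r_1$ and $j\leq2$,
\begin{equation}\label{Qinf}
\partial_r^j\Big[Q-(\omega^2-\mu^2)-\frac{2M(2\omega^2-\mu^2)}{r}\Big]=O(A^{-1}r^{-1-j}),\qquad \partial_\omega Q=2\omega+O(r^{-1}).
\end{equation}
Let $D':=D\setminus[\mu,\infty)$. For $\omega\in D'$ let $\kappa:=\sqrt{\mu^2-\omega^2}$, $\Re\kappa>0$, and let $f_\infty\sim r^{M(2\omega^2-\mu^2)/\kappa}e^{-\kappa r}$ be the decaying solution of \eqref{ode}. It is analytic in $\omega$ and real for real $\omega$. Notice that $\Re\kappa\geq\Im\omega$. So it suffices to find infinitely many $\omega\in D^+:=D\cap\{\Im\omega>0\}$ at which
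\[
z_H(\omega):=(f_H'/f_H)(r_1)\qquad\text{and}\qquad z_\infty(\omega):=(f_\infty'/f_\infty)(r_1)
\]
coincide. Let $k_0:=Q(r_1,\mu)^{1/2}\approx1/\ell$.

{\bf Step 2.} If $\omega\in D^+$ then $\Im Q>0$ on $[r_1,\infty)$, by \eqref{Qinf}. Hence
\begin{equation}\label{herg}
|f_\infty(r_1)|^2\Im z_\infty=\int_{r_1}^\infty\Im Q\,|f_\infty|^2\,dr>0 .
\end{equation}
For $\omega=\mu+is$ with $s>0$ small, \eqref{Qinf} gives $|Q|\gtrsim1/r$, $|Q'|\lesssim r^{-2}$ and $|Q''|\lesssim r^{-3}$ on $[r_1,\infty)$. Thus $\int_{r_1}^\infty|Q^{-1/4}(Q^{-1/4})''|\,dr\lesssim r_1^{-1/2}$. Since $\Im\sqrt{Q}>0$, the Liouville--Green theorem \cite[Chapter 6, Theorem 11.1]{Ol} applies along $[r_1,\infty)$. It gives $z_\infty=i\sqrt{Q(r_1)}\,(1+O(r_1^{-1/2}))$. Therefore
\begin{equation}\label{zinf}
|z_\infty(\mu+is)-ik_0|\leq k_0/4\qquad\text{for small }s>0 .
\end{equation}

{\bf Step 3.} We show that if $\ell$ is large enough then
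\begin{equation}\label{zH}
|z_H(\mu)-ik_0|>k_0/2 .
\end{equation}
Assume not, and let $f:=f_H$ and $\omega=\mu$. By \eqref{flux} we have $|f(r_1)|+\ell|f'(r_1)|\lesssim\ell^{1/2}$. Let $r_2:=\ell^2/A$. Since $|Q|\lesssim\ell^{-2}$ on $[r_2,r_1]$, Gronwall's inequality gives $|f(r_2)|\leq e^{C\ell}$.

We also have $|f(r_++1)|\leq e^{C\ell}$. Indeed, in the variable $\tau=\int dr/\Delta$ the function $p=\Delta^{-1/2}f$ solves $p_{\tau\tau}+\widetilde{Q}p=0$, where $|\widetilde{Q}-F^2|\lesssim\ell^2(r-r_+)$ for $r\leq r_++1$. On $\{r-r_+\leq\ell^{-2}\}$ we have $\int|\widetilde{Q}-F^2|\,d\tau\lesssim1$, so $|p|+|p_\tau|\lesssim1$ there. On the remaining interval let $\sigma:=\ell\sqrt{r-r_+}\geq1$. The logarithmic $\tau$-derivative of $\sigma^2|p|^2+|p_\tau|^2$ is $O(\sigma)$, and $\int\sigma\,d\tau\lesssim\ell$. This proves the bound.

On $[r_++1,r_2]$ we have $Q\leq C/r-\ell(\ell+1)/r^2\leq-\ell(\ell+1)/(2r^2)$, if $A$ is large. Also $|f|''\geq-Q|f|$. Comparison with the supersolutions $r^{\pm\ell/2}$ gives
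\[
|f(r)|\leq e^{C\ell}\big[((r_++1)/r)^{\ell/2}+(r/r_2)^{\ell/2}\big].
\]
So $|f|\leq(C/\ell)^{\ell/2}$ on $[\ell,\ell+1]$. As $Q=O(1)$ on this interval, $f'$ obeys a similar bound. This contradicts \eqref{flux} for large $\ell$.

{\bf Step 4.} Fix $\ell$ such that \eqref{zH} holds. By \eqref{flux} we may assume that $z_H$ is analytic and bounded in $D$, with $\Im z_H\geq c$. Let $z_H^*(\omega):=\overline{z_H(\overline{\omega})}$ and
\[
B(\omega):=\frac{f_\infty'(r_1)-z_Hf_\infty(r_1)}{f_\infty'(r_1)-z_H^*f_\infty(r_1)} .
\]
By \eqref{herg}, $B$ is analytic and bounded in $D^+$. It is analytic and of modulus $1$ on the real segment of $D'$. By \eqref{zinf} and \eqref{zH}, $|B(\mu+is)|\geq c$ for small $s>0$.

Suppose that $B$ has only finitely many zeros in $D^+$. After shrinking $D$, the function $U:=-\log|B|$ is harmonic and bounded below in $D^+$, and it vanishes on the real segment of $D'$. Since $U(\mu+is)\leq C$, Harnack's inequality gives $U(\mu-s+is/2)\leq C$. We now use the Poisson formula in the half disc with center $\mu-s$ and radius $3s/4$. Its kernel at the point $\mu-s+is/2$ is comparable to $\sin\vartheta$, so
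\[
\int_0^\pi\big|U(\mu-s+\tfrac34se^{i\vartheta})\big|\sin\vartheta\,d\vartheta\leq C .
\]
The same formula then gives $|\nabla U(\mu-s)|\leq C/s$. By the Cauchy--Riemann equations, a continuous argument of $B(\mu-s)$ is $O(\log(1/s))$ as $s\to0$.

On the other hand, for $\omega=\mu-s$ we have $Q\geq\mu s$ on $[r_1,M\mu/(3s)]$, by \eqref{Qinf}. By Sturm's theorem $f_\infty$ has at least $cs^{-1/2}$ zeros in $(r_1,\infty)$. So the Pr\"ufer angle of $f_\infty$ at $r_1$, followed continuously in $s$, has size $\gtrsim s^{-1/2}$. For real $\omega$ we have $\arg B=2\arg(f_\infty'-z_Hf_\infty)$, and this argument differs from the Pr\"ufer angle, up to sign, by $O(1)$. This is a contradiction. So $B$ has infinitely many zeros in $D^+$.
\end{proof}

\section{Analysis of the linear flow}\label{seclin}

\subsection{The two-norm estimate}

\begin{proposition}\label{twonorm}
Let $T\geq3$. Assume that either $s=4$ and $\LL=\LL_b$, or $s=5$ and $\LL$ is a $\delta$-perturbation of $\LL_b$, with $\delta$ small depending on $T$. If $\LL w=0$ in $[0,T]\times\Sigma_b$, where $w$ is smooth and has bounded support, then
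\begin{equation}\label{LY}
\|W(T)\|_s\leq C(1+T)^4\|W(0)\|_s+C_T\|W(0)\|_{s-1}.
\end{equation}
The constant $C$ does not depend on $T$.
\end{proposition}

\begin{proof}
{\bf Step 1.} We extend $\g_b$ to $\R^{1+3}$ by cutting off $\gamma_b$ inside $\{r<r_0\}$. We extend the coefficients of $\LL-\LL_b$ and the data $W(0)$ by fixed extension operators, and solve the extended equation for $t\in[-3,T+3]$. The solution is unchanged in $[0,T]\times\Sigma_b$. We multiply it by a cutoff in time, equal to $1$ on $[-2,T+2]$, and still call it $w$. In this proof $H^\sigma$ denotes the space-time Sobolev space on $\R^{1+3}$. The energy estimates give
\begin{equation}\label{stnorms}
\|w\|_{H^s}\leq C_T\|W(0)\|_s,\qquad \|w\|_{H^{s-1}}\leq C_T\|W(0)\|_{s-1}.
\end{equation}
On time intervals of bounded length they hold with constants independent of $T$. In particular
\begin{equation}\label{ends}
\|w\|_{H^s([-1,2]\times\R^3)}\leq C\|W(0)\|_s,\qquad \|W(T)\|_s\leq C\|w\|_{H^s([T-1,T]\times\Sigma_b)}.
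\end{equation}

Since $\det\g_b=-1$, we have $\LL_b=\partial_\al\g_b^{\al\be}\partial_\be+2\g_b^{\al\be}\Gamma_\al\partial_\be$ up to terms of order $0$, where $\partial_\al+\Gamma_\al$ is the connection acting on $w$. Let $p:=\g_b^{\al\be}\xi_\al\xi_\be$ and $\Gamma(\xi):=\g_b^{\al\be}\Gamma_\al\xi_\be$. Let $\mathbf{Q}$ be a self-adjoint pseudodifferential operator of order $2s-1$, with Hermitian principal symbol $\mathfrak{a}$. The principal symbol of $i(\mathbf{Q}\LL_b-\LL_b^*\mathbf{Q})$ is
\begin{equation}\label{symb}
\nabla_{H_p}\mathfrak{a}:=H_p\mathfrak{a}-2\mathfrak{a}\Gamma(\xi)-2\Gamma(\xi)^*\mathfrak{a}.
\end{equation}
This is the covariant derivative of the form $\mathfrak{a}$: if $e$ is parallel along a bicharacteristic then $H_p\langle\mathfrak{a}e,e\rangle=\langle(\nabla_{H_p}\mathfrak{a})e,e\rangle$.

{\bf Step 2.} Let $\theta_T(t,y)$ be a cutoff equal to $1$ on $[T-1,T]\times\Sigma_b$ and supported in $\{T-2<t<T+1,\ r>r_0\}$, and let $\mathfrak{e}_T:=\theta_T^2|\xi|^{2s}I$. On the null cone $\{p=0\}$ we define $\mathfrak{b}$ by
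\[
\nabla_{H_p}\mathfrak{b}=\mathfrak{e}_T,\qquad \mathfrak{b}=0\quad\text{for }t\geq T+1 .
\]
A null geodesic that meets the support of $\theta_T$ lies in $\{r>r_0\}$ at all earlier times, so Lemma \ref{geod} applies to it. Consider such a geodesic between a time in $[0,1]$, where its covector is $\xi$, and a time in $[T-2,T+1]$. Parallel transport of $w$ has norm $\lesssim(1+T)^4\be^{-2}$. Also $|H_pt|\approx|\xi|$ on the null cone. Hence, for $t\in[0,1]$,
\begin{equation}\label{bbound}
|\mathfrak{b}|\lesssim(1+T)^8\sup_{\be\leq C}\be^{2s-5}\,|\xi|^{2s-1}\lesssim(1+T)^8|\xi|^{2s-1}.
\end{equation}
We extend $\mathfrak{b}$ off the cone as a homogeneous Hermitian symbol with the same bound. Let $\theta_0(t)$ be smooth, equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$, and let $\mathfrak{a}:=\theta_0\mathfrak{b}$. Then
\[
\nabla_{H_p}\mathfrak{a}=\mathfrak{e}_T-\mathfrak{e}_0+p\,\mathfrak{f},\qquad \mathfrak{e}_0:=-\theta_0'\,(H_pt)\,\mathfrak{b},
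\]
for a symbol $\mathfrak{f}$ of order $2s-2$. All these symbols are supported in $0\leq t\leq T+1$. Their derivatives are bounded uniformly in $y$, with constants depending on $T$. We quantize $\mathfrak{a}$ and $\mathfrak{f}$ with kernels supported in $-1<t<T+2$, where $\LL w=0$.

We apply the sharp G{\aa}rding inequality to $\mathfrak{e}_0$, using \eqref{bbound}. Together with \eqref{symb} this gives
\begin{equation}\label{comm}
\begin{split}
\|\theta_Tw\|_{H^s}^2\leq{}&C(1+T)^8\|w\|^2_{H^s([-1,2]\times\R^3)}+C_T\|w\|^2_{H^{s-1/2}}\\
&+C_T\|(\LL-\LL_b)w\|_{H^{s-2}}\|w\|_{H^s}+C\big|\Im\langle(\LL-\LL_b)w,\mathbf{Q}w\rangle\big| .
\end{split}
\end{equation}

{\bf Step 3.} The second line of \eqref{comm} vanishes if $\LL=\LL_b$. Otherwise $s=5$, and we claim that it is at most $C_T\delta\|W(0)\|_5^2$. This is clear for the first term. For the second, let $J:=(1-\Delta_{t,y})^2$ and write $\mathbf{Q}=J\mathbf{Q}_1J$, where $\mathbf{Q}_1$ is self-adjoint of order $1$. Let $v:=Jw$. By \eqref{leib},
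\[
J(\LL-\LL_b)w=\partial_\al(A^{\al\be}\partial_\be v)+O_{L^2}(C_T\delta\|W(0)\|_5).
\]
The operator $\partial_\al A^{\al\be}\partial_\be$ is symmetric, so it remains to bound $\langle[\mathbf{Q}_1,\partial_\al A^{\al\be}\partial_\be]v,v\rangle$. The commutators $[\mathbf{Q}_1,\partial_\al]$ have order $1$. Since $A^{\al\be}$ is scalar, Calder\'on's commutator estimate \cite[Section 3.6]{Ta} gives $\|[\mathbf{Q}_1,A^{\al\be}]\|_{L^2\to L^2}\leq C_T\|A\|_{C^1}$. So this term is at most $C_T\delta\|v\|_{H^1}^2$, which proves the claim.

Finally $\|w\|^2_{H^{s-1/2}}\leq\|w\|_{H^s}\|w\|_{H^{s-1}}$. The estimate \eqref{LY} follows from \eqref{comm}, \eqref{stnorms}, \eqref{ends} and Young's inequality, if $\delta$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{dich}}
We use the following consequence of the mode stability theorem \cite[Theorem 1.1 and Section 7]{AHW}; for small $|a|$ see also \cite{HHV}. It is shown there that the Fourier transformed linearized Einstein operator in wave map gauge is invertible between weighted Sobolev spaces of high order, for $\Im\sigma\geq0$, $\sigma\neq0$. The time function $t_*$ used there is regular at the future horizon and satisfies $t_*=t'-r+O(\log r)$ at infinity.

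\begin{theorem}[\cite{AHW}]\label{ahw}
Let $|a|<M$, $r_-<r'_0<r_+$ and $\Im\sigma>0$. Let $f$ be a smooth stationary symmetric $2$-tensor in $\{r\geq r'_0\}$ that vanishes for large $r$. Then there is a stationary symmetric $2$-tensor $\Psi$, with $r^{-C}\Psi\in H^5$ for some $C$, such that $h=e^{-i\sigma t_*}\Psi$ solves $\square h_{\al\be}+2\mathbf{R}_{\al\mu\be\nu}h^{\mu\nu}=e^{-i\sigma t_*}f_{\al\be}$.
\end{theorem}

{\bf Step 1.} Fix $T\geq3$ and decompose $W=\chi(y/R)W+(1-\chi(y/R))W$, with $R$ large depending on $T$. The solution with the second data stays in a region where $\LL_b$ is an $O(1/R)$-perturbation of $\LL_\infty$. Proposition \ref{twonorm}, Lemma \ref{energy} (ii) and density give
\[
\|S_b(T)W\|_4\leq C(1+T)^4\|W\|_4+C_T\|\chi(y/R)W\|_3\qquad\text{for all }W\in X_b^4 .
\]
The last term is a compact seminorm on $X^4_b$, so it is at most $\|W\|_4$ on a closed subspace of finite codimension. Hence the essential norm of $S_b(T)$ is at most $C(1+T)^4$, and the essential growth bound of the semigroup is $\leq0$.

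We apply \cite[Corollary IV.2.11 and Theorem V.3.1]{EnNa}. For every $\eta>0$, the spectrum of the generator $\mathcal{A}_b$ in $\{\Re\zeta\geq\eta\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Choose $\eta>0$ which is not the real part of an eigenvalue of any $\mathcal{A}_{b_j}$, and let $\Pi_j$ be the spectral projection for $\{\Re\zeta>\eta\}$. Then (i) holds for some $0<\eta_-<\eta<\eta_+$.

{\bf Step 2.} We have $t=c_0(t'+\mathbf{v}\cdot x')$ with $c_0\geq1$ and $|\mathbf{v}|<1$, and $y$ is an invertible linear function of $x'$. Therefore
\[
e^{-i\sigma t'}\Psi(x')=e^{\zeta t}\widetilde{\Psi}(y),\qquad \zeta=-i\sigma/c_0,\qquad \widetilde{\Psi}=e^{i\sigma\mathbf{v}\cdot x'}\Psi .
\]
If $\Psi$ decays like $r^Ce^{-r\Im\sigma}$ then $\widetilde{\Psi}$ decays exponentially, because $|\mathbf{v}|<1$. So Proposition \ref{modes} gives infinitely many eigenvalues of $\mathcal{A}_{b_1}$ with $\Re\zeta>0$. We fix $\eta$ so small that $\dim E_1\geq3$.

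The semigroup is the direct sum of a metric part and a scalar part. Let $\Re\zeta>0$, and consider the equation $(\zeta-\mathcal{A}_b)W=\mathcal{F}$ for the metric part, where $\mathcal{F}$ is smooth with bounded support. It reduces to the equation in Theorem \ref{ahw} with $\sigma=ic_0\zeta$. By the remark above, the solution given by that theorem lies in $X_b^5$. So $\zeta-\mathcal{A}_b$ has dense range on the metric part. At an isolated eigenvalue of finite algebraic multiplicity the range is closed and proper. Thus $\zeta$ is not an eigenvalue of the metric part, which proves (ii).

{\bf Step 3.} Since $E_j$ has finite dimension, for (iii) it suffices to show that $W=0$ if the supremum vanishes. The solution $\psi$ is analytic in $t\in\R$, so it vanishes for $3M_j\leq r\leq4M_j$ and all $t$. The hypersurfaces $\{r=\mathrm{const}\}$ are noncharacteristic for $r>r_+$ and the coefficients are analytic. By Holmgren's theorem $\psi=0$ for $r>r_+$.

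Thus $W$ is a limit in $X_j^4$ of data supported in $\{r<r_+\}$. For such data the solution vanishes in $\Sigma_b$ after a finite time, because $dr/dt\leq-c$ along future causal curves in compact subsets of $\{r'_0\leq r<r_+\}$. By (i) these data lie in the kernel of $\Pi_j$. Hence $W=\Pi_jW=0$. \qed

\section{Proof of the bootstrap proposition}\label{secboot}

{\bf Step 1.} For now $T\geq3$ is arbitrary and $C$ is independent of $T$ and $R$. The equation \eqref{red} has the solution $w=0$. So, if $\delta_*$ is small, the standard local theory gives a smooth solution for $t\in[t_0,t_0+T]$, with bounded support and with $\|W(t)\|_5\leq C_T\delta_*$. From now on $\LL$ is the linear operator obtained by evaluating the coefficients on this solution, and $\mathcal{S}$ is its solution operator from $t_0$ to $t_0+T$. Let $W:=W(t_0)$ and $W':=\mathcal{S}W$, and let $\XX,\YY,\ZZ$ be the quantities associated to $W$.

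Assume that $R\gg T$ and $\delta_*\leq1/(10R)$. For $j\geq1$ the solution with data $\chi_jW$ is supported in $\{|x-z_j(t)|\leq3R\}$. There $\LL$ agrees, in the coordinates $(t,x-z_j(t))$, with a $C_T\delta_*$-perturbation of $\LL_{b_j}$. The solution with data $\chi_0W$ is supported at distance $\geq R/2$ from all the $z_j(t)$. There $\LL$ agrees with a $(C/R+C_T\delta_*)$-perturbation of $\LL_\infty$. Lemma \ref{energy} shows that $\|W(t)\|_5\leq C_T\ZZ$. Together with Proposition \ref{twonorm} it gives
\begin{equation}\label{Zest}
\ZZ(W')\leq C(1+T)^4\ZZ+C_T(\XX+\YY).
\end{equation}

{\bf Step 2.} Let $A_j:=S_j(T)\chi_jW$ for $j\geq1$, and $A_0:=\mathcal{S}\chi_0W$. By \eqref{diff},
\[
W'=\sum_{j=0}^NA_j+\mathcal{E},\qquad \|\mathcal{E}\|_4\leq C_T\delta_*\ZZ .
\]
The error also accounts for the replacement of $\dot z_j$ by $v_{b_j}$ in the time derivative of $w$. Let $\chi_j'$ be the cutoffs at time $t_0+T$. The support properties give
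\begin{equation}\label{split}
\chi_j'W'=A_j-(1-\chi_j')A_j+\chi_j'(A_0+\mathcal{E}),\qquad \chi_0'W'=\sum_{j=1}^N(1-\chi_j')A_j+\chi_0'(A_0+\mathcal{E}).
\end{equation}
By Proposition \ref{dich} (i) and Lemma \ref{energy} (ii),
\[
\sum_{j=1}^N\|\Pi_jA_j\|_4\geq ce^{\eta_+T}\XX,\qquad \|A_0\|_4+\sum_{j=1}^N\|(1-\Pi_j)A_j\|_4\leq Ce^{\eta_-T}\YY .
\]
Since $E_j$ has finite dimension, $\|(1-\chi_j')\Pi_jA_j\|_4\leq o_R\XX$, where $o_R\to0$ as $R\to\infty$ with $T$ fixed. Inserting these bounds in \eqref{split} we get
\begin{equation}\label{XYest}
\begin{split}
\XX(W')&\geq ce^{\eta_+T}\XX-Ce^{\eta_-T}\YY-o_R\XX-C_T\delta_*\ZZ,\\
\YY(W')&\leq Ce^{\eta_-T}\YY+o_R\XX+C_T\delta_*\ZZ .
\end{split}
\end{equation}

{\bf Step 3.} Let $\Theta:=(c/2)e^{\eta_+T}$. Fix $T$ so large that $\Theta\geq2$, $Ce^{\eta_-T}\leq\Theta/2$ and $C(1+T)^4\leq\Theta/2$. Let $L_0:=4C_T$. Choose $R$, and then $\delta_*$, so that $o_R+C_T\delta_*L\leq\al$. Then \eqref{cone}, \eqref{Zest} and \eqref{XYest} give
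\[
\XX(W')\geq\Theta\XX,\qquad \YY(W')\leq\al\Theta\XX,\qquad \ZZ(W')\leq L\Theta\XX .
\]
This completes the proof of Proposition \ref{boot}. \qed

\section{The constraint equations}\label{secconstr}

In this section $b=b_1$, so $a\neq0$, and $d_b$ denotes the data of $(\g_b,0)$ on $\{t=0\}$. Fix radii $r_0<\rho_1<\rho_2<r'_0$.

\begin{proposition}\label{glue}
Let $V_0$ be a three dimensional normed space of smooth scalar data $(\dot\phi_0,\dot\phi_1)$ supported in $\{\rho_2<r<R_0\}$, and let $\Omega:=\{\rho_1\leq r\leq R_0\}$. There is a constant $C=C(V_0,R_0)$ such that the following holds for small $\delta$. Let $d$ be an initial data set near $\Omega$ with $\|d-d_b\|_{C^6(\Omega)}\leq\delta$. Then there are a unit vector $e_0\in V_0$ and initial data sets $d_\eps$, $0<\eps\ll1$, such that $d_\eps-d$ is supported in $\Omega$ and is $O(\eps)$ in every $C^k$ norm. Moreover, the scalar part of $d_\eps-d$ equals $\eps e_0$ in $\{r\geq\rho_2\}$, and its metric part has norm at most $C(\delta+\eps)\eps$ in $H^5\times H^4$.
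\end{proposition}

\begin{proof}
{\bf Step 1.} We use the variables $H^{ij}:=\det(\overline{g})\,\overline{g}^{ij}$ and $P^{ij}:=k^{ij}-(\operatorname{tr}k)\overline{g}^{ij}$ in place of $(\overline{g},k)$. A direct calculation shows that $\det(\overline{g})\overline{R}+\partial_i\partial_jH^{ij}$ contains no second derivatives. So the constraints \eqref{constr} are equivalent to the \emph{semilinear} system
\begin{equation}\label{semi}
\Phi(d):=\mathrm{Div}(H,P)+\mathcal{N}(H,\partial H,P,\phi_0,\partial\phi_0,\phi_1)=0,\qquad \mathrm{Div}(H,P):=(\partial_i\partial_jH^{ij},\partial_jP^{ij}),
\end{equation}
with $\mathcal{N}$ smooth.

Let $H^\sigma_\Omega$ denote the functions in $H^\sigma(\R^3)$ supported in $\Omega$. In this step $\equiv$ means equality up to a finite rank operator, with values in smooth functions supported in $\Omega$. The Bogovskii operators \cite{CoMc} and a partition of unity give operators $\mathcal{B}^i:H^\sigma_\Omega\to H^{\sigma+1}_\Omega$, the same for all $\sigma\geq0$, with $\partial_i\mathcal{B}^if\equiv f$. Given $f=(f^0,f^i)$ let
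\[
A^{ij}:=\mathcal{B}^jf^i,\qquad B^{ijk}:=\mathcal{B}^kA^{[ij]},\qquad G_0f:=\big(\mathcal{B}^{(i}\mathcal{B}^{j)}f^0,\ A^{(ij)}+\partial_k(B^{ikj}+B^{jki})\big).
\]
Then $G_0:H^\sigma_\Omega\to H^{\sigma+2}_\Omega\times H^{\sigma+1}_\Omega$ and $\mathrm{Div}\,G_0f\equiv f$.

{\bf Step 2.} Let $\Phi'$ be the derivative of $\Phi$ at $d_b$ with respect to $(H,P)$. By Step 1, $\Phi'G_0-I$ is compact on $H^3_\Omega$. So $\Phi':H^5_\Omega\times H^4_\Omega\to H^3_\Omega$ has closed range of finite codimension. The annihilator of the range is the kernel of the adjoint in the interior of $\Omega$. By Moncrief's theorem \cite{Mo} this is the space of Killing fields of the development of $\Omega$. Since $a\neq0$, it is spanned by $\xi_1=\partial_u$ and $\xi_2=\partial_\varphi$.

Let $\mathcal{J}_1,\mathcal{J}_2$ be the corresponding functionals, which integrate the $(\xi_i,\mathbf{n})$ component of the Einstein equations over the slice, where $\mathbf{n}$ is the future unit normal. Choose smooth $\be_1,\be_2$ supported in $\Omega$ with $\mathcal{J}_i(\be_j)=\delta_{ij}$. The operator $\Phi'G_0$ has index $0$, and the range of $\Phi'$ together with $\be_1,\be_2$ spans $H^3_\Omega$. We can therefore find $G\equiv G_0$ and a bounded linear map $\mathbf{c}:H^3_\Omega\to\R^2$ such that
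\[
f\mapsto\Phi'Gf+\mathbf{c}(f)\cdot\be\qquad\text{is an isomorphism of }H^3_\Omega .
\]

Let $V$ be a finite dimensional space of smooth scalar data supported in $\Omega$. For small $e\in V$ and $d$ close to $d_b$, the implicit function theorem gives a solution $f=f_d(e)\in H^3_\Omega$ of
\begin{equation}\label{proj}
\Phi(d+(Gf,e))-\Phi(d)+\mathbf{c}(f)\cdot\be=0 .
\end{equation}
It depends smoothly on $(d,e)$, and $f_d(0)=0$. By \eqref{semi}, the equation \eqref{proj} expresses $f$ through terms that are one derivative smoother than $f$. So $f_d(e)$ is smooth and is $O(|e|)$ in every $C^k$ norm. If $\Phi(d)=0$ and $\mathbf{c}_d(e):=\mathbf{c}(f_d(e))=0$, then $d+(Gf,e)$ is an initial data set.

The scalar field enters $\Phi$ quadratically at $d_b$. Hence $f_{d_b}(e)=O(|e|^2)$, and
\begin{equation}\label{fsmall}
\|f_d(e)\|_{H^3}\lesssim(\delta+|e|)|e| .
\end{equation}
Applying $\mathcal{J}_i$ to \eqref{proj} we find
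\begin{equation}\label{quad}
\mathbf{c}_{d_b}(e)=q(e)+O(|e|^3),\qquad q(e):=\Big(\int T[e](\xi_i,\mathbf{n})\Big)_{i=1,2},
\end{equation}
where $T[e]$ is the energy-momentum tensor of the linear Klein-Gordon field with data $e$.

{\bf Step 3.} The direction of $q$ can be prescribed using data inside the black hole. At a point of $\{\rho_1<r<\rho_2\}$ off the axis, $\xi_1,\xi_2$ span a spacelike plane. So $(\g_b(\ell,\xi_1),\g_b(\ell,\xi_2))$ takes every nonzero value as $\ell$ ranges over the future null vectors at that point. Consider the data
\[
\dot\phi_0=\nu^{-1}\chi_*\cos(\nu\ell_iy^i),\qquad \dot\phi_1=-\chi_*\,\g_b(\ell,\mathbf{n})\sin(\nu\ell_iy^i),
\]
in one component of the field, where $\chi_*$ is a bump function with small support near the point and $\nu$ is large. Then $T$ is approximately $\chi_*^2\sin^2(\nu\ell_iy^i)\,\ell^\flat\otimes\ell^\flat$. So the direction of $q$ is as close as we wish to that of $-(\g_b(\ell,\xi_1),\g_b(\ell,\xi_2))$.

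Let $\mathcal{C}_1,\mathcal{C}_2,\mathcal{C}_3\subseteq\R^2$ be narrow closed sectors, around three directions at mutual angles $2\pi/3$. We choose nine such packets with disjoint supports, three for each sector. They span three dimensional spaces $V_i$ with $q(V_i\setminus\{0\})\subseteq\mathcal{C}_i\setminus\{0\}$. We apply Step 2 with $V:=V_0\oplus V_1\oplus V_2\oplus V_3$.

The derivative $D\mathbf{c}_d(0)$ has rank at most $2$. So there are unit vectors $e_i\in V_i\cap\ker D\mathbf{c}_d(0)$, $0\leq i\leq3$. The function
\[
\Xi(\eps,\theta):=\eps^{-2}\,\mathbf{c}_d\big(\eps(e_0+\theta_1e_1+\theta_2e_2+\theta_3e_3)\big)
\]
is then smooth. By \eqref{quad} and the disjointness of the supports,
\[
\Xi(\eps,\theta)=q(e_0)+\sum_{i=1}^3\theta_i^2q(e_i)+O(\delta+\eps),
\]
in $C^1$ on bounded sets of $\theta$. Fix $\theta_3$ large. The vector $-q(e_3)$ lies strictly inside the cone spanned by $q(e_1),q(e_2)$. So the main term has a zero $(\theta_1,\theta_2)$ with $1\leq\theta_1,\theta_2\leq C$, and this zero is nondegenerate, uniformly in the choice of the unit vectors. Hence $\Xi(\eps,\cdot)$ has a nearby zero for small $\delta$ and $\eps$. This defines $d_\eps$, and the bound on its metric part follows from \eqref{fsmall}.
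\end{proof}

\section{The main theorems}\label{secmain}

\subsection{Proof of Theorem \ref{Inst}}
We may assume that $a_1\neq0$. Let $T$ and $L_0$ be as in Proposition \ref{boot}.

{\bf Step 1.} Let $\al$ be a small constant, depending only on $\bb$ and $\VV$, to be fixed in Step 2. For scalar data $e$, let $W_e\in X_1^4$ be the corresponding pair $(w,\partial_tw)$, $w=(0,\psi)$, computed with the lapse and shift of $\g_{b_1}$. We approximate a three dimensional subspace of $E_1$ by smooth compactly supported data. This gives $V_0$ and $R_0$ as in Proposition \ref{glue}, such that
\[
W_e\neq0,\qquad \|(1-\Pi_1)W_e\|_4\leq(\al/2)\|\Pi_1W_e\|_4\qquad\text{for all }e\in V_0\setminus\{0\}.
\]
Fix $L\geq L_0$ such that $\|W_e\|_5\leq(L/2)\|\Pi_1W_e\|_4$ on $V_0$. Then fix $R$ and $\delta_*$ as in Proposition \ref{boot}, with $\chi_1=1$ on $\Omega$ and $\delta_*\ll\delta_2$.

Let $(\g,\phi)$ be $(\bb,\delta_1)$-close, with $\delta_1\ll\delta_*$. Proposition \ref{glue}, applied around the first black hole, gives data $d_\eps$ that satisfy (i). On $\UU'_0$ the data for \eqref{red} are
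\[
W(0)=\eps\big(W_{e_0}+O(\delta_1+\eps)\big)\qquad\text{in }X^5_1,
\]
and they are supported in $\Omega$. So $W(0)$ satisfies \eqref{cone}, and $\XX(W(0))\approx\ZZ(W(0))\approx\eps$.

{\bf Step 2.} Let $\XX_k,\ZZ_k$ be the values of $\XX,\ZZ$ at time $kT$. As long as $\ZZ_k\leq\delta_*$, Proposition \ref{boot} continues the solution for a time $T$, preserves \eqref{cone}, and gives $\XX_{k+1}\geq2\XX_k$ and $\ZZ_{k+1}\leq C_1\ZZ_k$. Hence there is a first $k$ with $\ZZ_k>\delta_*/C_1$. It satisfies $\ZZ_k\leq\delta_*$ and $k\approx\log(1/\eps)$. Let $T_\eps:=kT+1$. Then (ii) follows by Sobolev embedding.

By \eqref{cone} we have $\XX_k\geq\delta_*/(C_1L)$. Choose $j$ with $\|\Pi_j\chi_jW(kT)\|_4\geq\XX_k/N$. For $t\in[kT,kT+1]$ and $3M_j\leq r^{(j)}\leq4M_j$, the solution $w$ coincides with the solution of $\LL w=0$ with data $\chi_jW(kT)$. By \eqref{diff} and \eqref{cone}, the latter differs from $S_j(t-kT)\Pi_j\chi_jW(kT)$ by at most $C(\al+\delta_*L)\XX_k$ in $X_j^4$. Proposition \ref{dich} (iii) shows that, in this set,
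\[
\sup|\psi|\geq\big(c/N-C\al-C\delta_*L\big)\XX_k\geq\frac{c\,\delta_*}{2NC_1L}=:2\delta_0,
\]
provided that $\al$ and $\delta_*$ were chosen small enough. We take $\delta_1<\delta_0$. Since $\phi_\eps=\phi+\psi$ and $|\phi|\leq\delta_1$, this proves (iii). \qed

\subsection{Proof of Theorem \ref{Main}}
The coordinates of a final region may depend on the data in an arbitrary way. We therefore use a curvature invariant to locate the black holes.

{\bf Step 1.} Let
\[
\mathcal{I}:=\big[(\mathbf{R}_{\al\be\mu\nu}\mathbf{R}^{\al\be\mu\nu})^2+({}^*\mathbf{R}_{\al\be\mu\nu}\mathbf{R}^{\al\be\mu\nu})^2\big]^{1/2}.
\]
On Kerr $\mathcal{I}=48M^2\varrho^{-6}$. Consider the condition
\begin{equation}\label{inv}
18^{-3}<M_j^4\,\mathcal{I}/48<8^{-3}.
\end{equation}
On Kerr we have $9M^2\leq\varrho^2\leq17M^2$ for $3M\leq r\leq4M$, while $\varrho^2\leq4M^2$ for $r=r_0$ and $\varrho^2\geq25M^2$ for $r=5M$. We can therefore fix $\delta_2=\delta_2(\bb)$ so small that the following holds, for every metric within $\delta_2$ in $C^2$ of a $(\bb,\delta_2)$-close one, wherever it is defined. The condition \eqref{inv} holds in the shell $\{3M_j\leq r^{(j)}\leq4M_j\}$, and the field $\partial_t+\dot z_j\cdot\nabla$ is uniformly timelike there. The condition \eqref{inv} fails for $r^{(j)}=r_{0,j}$ and for $r^{(j)}=5M_j$. Let $\delta_1=\delta_1(\bb)$ and $\delta_0$ be given by Theorem \ref{Inst}.

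For $\omega=(s,\tau)\in S\times\R$, let $p(d,\omega)\in\MM(d)$ be the point reached at proper time $\tau$ by the geodesic normal to $S$ at $s$, if it exists. The map $p(d,\cdot)$ is continuous on an open set. It is onto $\MM(d)$, since in a globally hyperbolic space-time every point is joined to a smooth spacelike Cauchy hypersurface by a maximizing normal geodesic.

Fix a countable dense subset of $S\times\R$. For $\omega_1,\ldots,\omega_N$ in this set, let $\KK=\KK(\bb,\omega_1,\ldots,\omega_N)$ be the set of $d\in\DD$ for which $\MM(d)$ has a $(\bb,\delta_1)$-final region with
\[
p(d,\omega_j)\in\{0<t<1,\ 3M_j<r^{(j)}<4M_j\}\qquad\text{for all }j .
\]
The set in part (i) is the union of these countably many sets. We show that each of them is nowhere dense.

{\bf Step 2.} Let $\mathcal{O}$ be the set of $d\in\DD$ with the following property. For some $j$, the point $p(d,\omega_j)$ is the initial point of a compact future directed timelike curve along which \eqref{inv} holds, and at whose endpoint $|\phi|>\delta_0$. This property involves strict inequalities on a compact subset of $\MM(d)$. By Cauchy stability \cite{Ri} and property (a), the set $\mathcal{O}$ is open.

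We claim that $\mathcal{O}\cap\KK=\emptyset$. If $d$ is in both sets, the curve starts in the shell around the $j$-th black hole of a final region. The function $t$ increases along it, and by Step 1 it cannot reach $r^{(j)}=r_{0,j}$ or $r^{(j)}=5M_j$. Since the final region is closed in $\MM(d)$, the whole curve stays in it. So $|\phi|\leq\delta_1<\delta_0$ at the endpoint, which is a contradiction.

{\bf Step 3.} We show now that $\KK\subseteq\overline{\mathcal{O}}$. Let $d\in\KK$, and let $S'$ be a Cauchy hypersurface of $\MM(d)$ that contains $\UU_0$. Theorem \ref{Inst} gives data $d'_\eps$ on $S'$, which differ from the induced data only in a compact set $\Omega$.

The reduced equations \eqref{red} are tensorial, so they make sense on all of $\MM(d)$. We solve them with the data $d'_\eps$, in both time directions. By finite speed of propagation the solution $w_\eps$ vanishes outside $J^+(\Omega)\cup J^-(\Omega)$, and this set meets $S$ in a compact set. By Cauchy stability, for small $\eps$ the solution exists in a globally hyperbolic neighborhood of $S$, $S'$ and any given compact set, and $w_\eps\to0$ in $C^\infty_{loc}$. So it induces initial data sets $d_\eps$ on $S$, which equal $d$ outside a fixed compact set and converge to $d$ in $C^\infty$. By property (b), $d_\eps\to d$ in $\DD$.

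The data $d_\eps$ and $d'_\eps$ have the same maximal development. It contains the solution $(\g_\eps,\phi_\eps)$ of Theorem \ref{Inst}, in the interior of $\UU'\cap\{t\leq T_\eps\}$. In the coordinates of $\UU$ we have $p(d_\eps,\omega_j)\to p(d,\omega_j)$. Thus, for small $\eps$, these points lie in the shells $\{3M_j<r^{(j)}<4M_j\}$ with $0<t<1$.

By Theorem \ref{Inst} (iii), one of the shells contains a point with $t\geq T_\eps-2$ at which $|\phi_\eps|>\delta_0$. Since $T_\eps\to\infty$ and the shell is connected, we can join $p(d_\eps,\omega_j)$ to this point by a curve in the shell whose tangent is close to $\partial_t+\dot z_j\cdot\nabla$. By Step 1 this curve is timelike and satisfies \eqref{inv}. Hence $d_\eps\in\mathcal{O}$.

We have shown that $\KK\subseteq\overline{\mathcal{O}}\setminus\mathcal{O}$. This is the boundary of an open set, so it is nowhere dense. This proves (i).

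{\bf Step 4.} Given a rotating $\bb'$, let $\bb$ be obtained from it by slightly increasing each radius $r_{0,j}$. The tensors $\gamma_b$ depend continuously on $b$ in the norm of \eqref{close}. So, for all $\bb''$ in a neighborhood of $\bb'$ and all small $\delta$, every $(\bb'',\delta)$-final region contains a $(\bb,\delta_1(\bb))$-final region. For each $N$ the space of rotating parameters is second countable, so countably many such neighborhoods cover it. The set in (ii) is therefore contained in a countable union of sets as in (i). This completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{AHW} L. Andersson, D. H\"afner, and B. F. Whiting, Mode analysis for the linearized Einstein equations on the Kerr metric: the large $\mathfrak{a}$ case, arXiv:2207.12952.
\bibitem{ArDu} A. Arvanitaki and S. Dubovsky, Exploring the string axiverse with precision black hole physics, Phys. Rev. D 83 (2011), 044026.
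\bibitem{ChSh} O. Chodosh and Y. Shlapentokh-Rothman, Time-periodic Einstein--Klein--Gordon bifurcations of Kerr, Comm. Math. Phys. 356 (2017).
\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, Comm. Math. Phys. 14 (1969).
\bibitem{ChKl} D. Christodoulou and S. Klainerman, The global nonlinear stability of the Minkowski space, Princeton University Press, 1993.
\bibitem{ChDe} P. T. Chru\'sciel and E. Delay, On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications, M\'em. Soc. Math. Fr. 94 (2003).
\bibitem{CoSc} J. Corvino and R. Schoen, On the asymptotics for the vacuum Einstein constraint equations, J. Differential Geom. 73 (2006).
\bibitem{CoMc} M. Costabel and A. McIntosh, On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, Math. Z. 265 (2010).
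\bibitem{CzRo} S. Czimek and I. Rodnianski, Obstruction-free gluing for the Einstein equations, arXiv:2210.09663.
\bibitem{DaRo} M. Dafermos and I. Rodnianski, Lectures on black holes and linear waves, arXiv:0811.0354.
\bibitem{DDR} T. Damour, N. Deruelle, and R. Ruffini, On quantum resonances in stationary geometries, Lett. Nuovo Cimento 15 (1976).
\bibitem{De} S. Detweiler, Klein-Gordon equation and rotating black holes, Phys. Rev. D 22 (1980).
\bibitem{EnNa} K.-J. Engel and R. Nagel, One-parameter semigroups for linear evolution equations, Springer, 2000.
\bibitem{FSV} S. Friedlander, W. Strauss, and M. Vishik, Nonlinear instability in an ideal fluid, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).
\bibitem{GKS} E. Giorgi, S. Klainerman, and J. Szeftel, Wave equations estimates and the nonlinear stability of slowly rotating Kerr black holes, Pure Appl. Math. Q. 20 (2024).
\bibitem{HHV} D. H\"afner, P. Hintz, and A. Vasy, Linear stability of slowly rotating Kerr black holes, Invent. Math. 223 (2021).
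\bibitem{Hi0} P. Hintz, Resonance expansions for tensor-valued waves on asymptotically Kerr--de Sitter spaces, J. Spectr. Theory 7 (2017).
\bibitem{Hi} P. Hintz, Nonlinear stability of subextremal Kerr black holes, arXiv:2606.28253.
\bibitem{IoPa} A. D. Ionescu and B. Pausader, The Einstein-Klein-Gordon coupled system: global stability of the Minkowski solution, Annals of Mathematics Studies 213, Princeton University Press, 2022.
\bibitem{KeLi} G. Keller and C. Liverani, Stability of the spectrum for transfer operators, Ann. Scuola Norm. Sup. Pisa 28 (1999).
\bibitem{KlSz} S. Klainerman and J. Szeftel, Kerr stability for small angular momentum, Pure Appl. Math. Q. 19 (2023).
\bibitem{LeMa} P. G. LeFloch and Y. Ma, The global nonlinear stability of Minkowski space for self-gravitating massive fields, Comm. Math. Phys. 346 (2016).
\bibitem{MOT} Y. Mao, S.-J. Oh, and Z. Tao, Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties, arXiv:2308.13031.
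\bibitem{Ma} J.-A. Marck, Parallel-tetrad on null geodesics in Kerr--Newman space-time, Phys. Lett. A 97 (1983).
\bibitem{Mo} V. Moncrief, Spacetime symmetries and linearization stability of the Einstein equations I, J. Math. Phys. 16 (1975).
\bibitem{Ol} F. W. J. Olver, Asymptotics and special functions, Academic Press, 1974.
\bibitem{Pe} R. Penrose, Some unsolved problems in classical general relativity, in Seminar on Differential Geometry, Princeton University Press, 1982.
\bibitem{Ri} H. Ringstr\"om, The Cauchy problem in general relativity, European Mathematical Society, 2009.
\bibitem{Sh} Y. Shlapentokh-Rothman, Exponentially growing finite energy solutions for the Klein-Gordon equation on sub-extremal Kerr spacetimes, Comm. Math. Phys. 329 (2014).
\bibitem{Sz} J. Szeftel, Kerr stability in the full subextremal range, arXiv:2609.40068.
\bibitem{Ta} M. E. Taylor, Pseudodifferential operators and nonlinear PDE, Birkh\"auser, 1991.
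\bibitem{Vi} M. Vishik, Spectrum of small oscillations of an ideal fluid and Lyapunov exponents, J. Math. Pures Appl. 75 (1996).
\bibitem{Wa} Q. Wang, An intrinsic hyperboloid approach for Einstein Klein-Gordon equations, J. Differential Geom. 115 (2020).
\bibitem{Wh} B. F. Whiting, Mode stability of the Kerr black hole, J. Math. Phys. 30 (1989).
\bibitem{ZoEa} T. Zouros and D. Eardley, Instabilities of massive scalar perturbations of a rotating black hole, Ann. Physics 118 (1979).
\end{thebibliography}

\end{document}
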